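\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}{Example}
\newtheorem*{claim}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\poly}{poly}

\title{Algebraic Closure of Matrix Sets Generated by Context-Free Grammars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Zariski closure of a set of rational matrices is known to be computable when the set is the morphic image of a regular or one-counter language. We prove that it is computable for every context-free language. It follows that one can compute all polynomial invariants of affine programs with recursive procedures. The result extends to multiple context-free languages and to weighted tree automata. Our algorithm takes triply exponential time for context-free languages and doubly exponential time for regular ones. The latter is the first elementary bound for the closure of a finitely generated matrix monoid. In both cases we give a matching lower bound on the degree of the output. The central step is to show that derivation trees of bounded Strahler number already yield a dense subset.
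\end{abstract}

\section{Introduction}

\subsection{Context}
Let $\varphi:\Sigma^*\to M_d(\Q)$ be a monoid morphism and $L\subseteq\Sigma^*$ a language. The polynomials that vanish on $\varphi(L)$ form an ideal, whose zero set is the Zariski closure $\cl{\varphi(L)}$. By \emph{computing the closure} we mean finding generators of this ideal. If $L$ is the set of execution paths of a program with affine assignments and nondeterministic branching, then the ideal describes all polynomial invariants of the program.

Derksen, Jeandel and Koiran~\cite{DJK} computed the closure of a finitely generated matrix group. Hrushovski, Ouaknine, Pouly and Worrell~\cite{HOPW} did so for monoids, and hence for regular languages. Programs with recursive calls give rise to context-free languages. For such programs the invariants of any fixed degree can be found by linear algebra~\cite{MOS}, but it has been open whether all of them can be found; see~\cite[Section~8]{MPS}. The closest result to ours is due to Ait El Manssour, Naraghi, Shirmohammadi and Worrell~\cite{ANSW}. They compute the closure for one-counter languages, prove it uncomputable for indexed languages, and leave the context-free case open. Linear and finite-index grammars have also been studied in connection with quantum automata, where the matrices are orthogonal~\cite{BCD,BDP}.

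Little is known about complexity. For groups, Nosan et al.~\cite{NPSSW} give a tenfold exponential time bound. For monoids, the existence of an elementary bound is listed as open in~\cite[Section~8]{AGLSW}.

\subsection{Main Results}
Throughout, $s\ge2$ is the bit size of the input, and $\poly$ denotes a polynomial with absolute coefficients.

\begin{theorem}\label{thm:cf}
There is an algorithm that, given a context-free grammar $G$ and a morphism $\varphi:\Sigma^*\to M_d(\Q)$, computes $\cl{\varphi(L(G))}$. If $G$ has $k$ nonterminals and right-hand sides of length at most two, then it runs in time
\[ s^{2^{2^{\poly(k+d)}}}. \]
\end{theorem}

Any grammar can be put in this form in polynomial time. Since one-counter languages are context-free, Theorem~\ref{thm:cf} contains the decidability results of~\cite{ANSW}. For regular languages we save one exponential.

\begin{theorem}\label{thm:reg}
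If $L$ is given by a nondeterministic automaton with $k$ states, then $\cl{\varphi(L)}$ can be computed in time $s^{2^{\poly(k+d)}}$. In particular, the closure of a finitely generated submonoid of $M_d(\Q)$ can be computed in time $s^{2^{\poly(d)}}$, which is polynomial for fixed $d$.
\end{theorem}

If the output polynomials are written densely, then neither theorem can be improved by an exponential.

\begin{theorem}\label{thm:lower}
Let $m\ge1$ and $d=2m+2$. There is a context-free instance of dimension $d$ and size $\poly(m)$ such that every system of equations defining its closure has degree at least $2^{\ell/d^2}$, where $\ell=2^{2^m-1}$. There is a finitely generated monoid for which the same holds with $\ell=2^m-1$.
\end{theorem}

We derive Theorem~\ref{thm:cf} from a statement about trees, which has further consequences.

\begin{corollary}\label{cor:apps}
The following are computable:
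\begin{enumerate}
\item the ideal of all polynomial invariants at each location of an affine program with recursive procedures, local variables, value parameters and return values;
\item $\cl{\varphi(L)}$ for a multiple context-free language $L$;
\item $\cl{\varphi(L)}$ for the reachability language $L$ of an integer VASS with any number of counters.
\end{enumerate}
\end{corollary}

The counters of an integer VASS may become negative. Item~3 thus extends the \textsc{Zero Closure} algorithm of~\cite{ANSW} from one counter to several.

\subsection{Example}
\begin{example}\label{ex:brackets}
The grammar $X\to XX\mid aX\bar a\mid bX\bar b\mid c$ has two kinds of brackets, and its language is not a one-counter language. Put
\[
\varphi(a)=\varphi(\bar a)^{-1}=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\varphi(b)=\varphi(\bar b)^{-1}=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
\varphi(c)=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
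\]
Derivations of bounded depth give finite sets, so unfolding the grammar never reaches the closure. Let us bound the branching instead. The monoid generated by $\varphi(a)$ and $\varphi(b)$ is dense in $\mathrm{SL}_2$. Derivations that avoid $X\to XX$ therefore give a dense subset of the rank-one idempotents, a surface with equations $\det x=0$ and $\operatorname{tr}x=1$. Products of two such idempotents are dense in the hypersurface $\det x=0$. Every word of the language contains $c$, so this hypersurface is the whole closure. \hfill$\blacktriangleleft$
\end{example}

\subsection{Discussion}
Our method applies whenever each computed value is used at most once. Some such restriction is needed, because the closure is uncomputable for polynomial programs~\cite{HOPW}, which copy values, and for indexed grammars~\cite{ANSW}, which copy stacks. We do not settle the question from~\cite{ANSW} about VASS with two or more nonnegative counters. We have made no attempt to optimize the polynomials in our exponents.

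\section{Summary and Overview}

\subsection{Tree Setting}
A \emph{weighted tree automaton} of dimension $n$ is a finite set of symbols of arity $0$, $1$ or $2$, with a multilinear map $\mu_f:(\Q^n)^k\to\Q^n$ for each symbol $f$ of arity $k$. Let $T$ be the set of finite trees over these symbols. Evaluating a tree $t$ from the leaves upwards gives a vector $\mu(t)$. The \textsc{Tree Closure} problem is to compute $\cl{\mu(T)}$.

A \emph{context} is a tree with one hole $\Box$ in place of a leaf. Its \emph{side trees} are the subtrees that hang off the path from the root to the hole. By multilinearity, a context $C$ has a matrix $\mu(C)\in M_n(\Q)$ with $\mu(C[t])=\mu(C)\mu(t)$.

It is convenient to allow sorts and affine maps. A \emph{multi-affine system} has finitely many sorts $X$, each with a space $\Q^{n_X}$. It has finitely many rules $X\leftarrow F(X_1,\dots,X_k)$, where $k\ge0$ and $F$ is a rational polynomial map that is affine in each argument. The sets $V(X)\subseteq\Q^{n_X}$ are the least sets closed under the rules.

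\begin{proposition}\label{prop:sorts}
Computing $\cl{V(X)}$ reduces to \textsc{Tree Closure}. If all rules have arity at most two, then the reduction takes polynomial time, preserves arities, and yields dimension $n=\sum_X(n_X+1)$.
\end{proposition}

The proof is in Appendix~\ref{app:sorts}, together with that of Corollary~\ref{cor:apps}. A grammar and a morphism form a multi-affine system whose sorts are the nonterminals, each with space $M_d(\Q)$. The production $X\to u_0X_1u_1\cdots X_ku_k$ becomes the map $(x_1,\dots,x_k)\mapsto\varphi(u_0)x_1\varphi(u_1)\cdots x_k\varphi(u_k)$.

\subsection{Trees of Bounded Strahler Number}
A leaf has \emph{Strahler number} $0$, and a unary node has the number of its child. A binary node whose children have numbers $i$ and $j$ has number $\max(i,j)$ if $i\ne j$, and $i+1$ if $i=j$. Let $T_k$ be the set of trees whose root has number at most $k$, and put $T_{-1}=\emptyset$.

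\begin{theorem}\label{thm:strahler}
Let $\kappa(n):=2^{102n^6}$. Every weighted tree automaton of dimension $n$ satisfies $\cl{\mu(T)}=\cl{\mu(T_{\kappa(n)})}$.
\end{theorem}

The sets $T_k$ correspond to the Newton iterates of Esparza, Kiefer and Luttenberger~\cite{EKL}, so the theorem says that Newton iteration terminates in the Zariski topology. This is not a formal consequence of Noetherianity, since ascending chains of closed sets, and even of closed monoids, can be infinite.

The proof rests on a replacement principle. In every long product of rational matrices, some factor can be replaced by an element of the closed monoid generated by the matrices to its right. A tree of large Strahler number has a path along which the side trees become simpler as one descends. On this path the principle exchanges one complicated context for arbitrarily many simpler ones, and such exchanges terminate.

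\subsection{Approximation by Patterns}
\begin{theorem}\label{thm:level}
For every $k\ge0$, the closure $\cl{\mu(T_k)}$ can be computed in time $s^{2^{(k+1)\poly(n)}}$.
\end{theorem}

Taking $k=\kappa(n)$ solves \textsc{Tree Closure} and, with Proposition~\ref{prop:sorts}, proves Theorem~\ref{thm:cf}. A finite automaton gives rules of arity at most one. In that case $T=T_0$, and we obtain Theorem~\ref{thm:reg}.

To prove Theorem~\ref{thm:level} we bound the degree of the generators of the ideal, and then find them by linear algebra. The same two steps are used for groups in~\cite{NPSSW}. For the degree bound we describe closures by \emph{patterns}, which are formulas in which some matrices may be raised to arbitrary powers. Patterns are irreducible, so a product of patterns has a generic rank. An induction on this rank shows that short products of small patterns cover the closure of a monoid. Induction on rank is also the method of~\cite{HOPW} and, for finite monoids, of~\cite{BHKST}. Using the generic rank lets us work with rational matrices of controlled height throughout.

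\section{Rank-Stable Factors in Matrix Products}
Write $\K:=\cl\Q$ and $M_n:=M_n(\K)$. A matrix $b$ is \emph{stable} if $\rk b=\rk b^2$. Matrices $b_1,\dots,b_m$ form a \emph{rank-stable family of rank $r$} if $\rk b_i=\rk(b_ib_j)=r$ for all $i,j$. Each $b_i$ is then injective on each $\im b_j$. Hence every nonempty product of members of the family is stable, and it has the image of its first factor and the kernel of its last.

The next lemma is not new in substance. The use of exterior algebra for this purpose goes back to~\cite{HOPW,BHKST,ANSW}, and it is combined with Ramsey's theorem in~\cite{GLSW}. We prove the form that we need.

\begin{lemma}\label{lem:ramsey}
Every sequence of at least $\rho(n,m):=2^{6n^2m}$ matrices in $M_n$ contains $m$ adjacent nonempty segments whose products form a rank-stable family.
\end{lemma}

\begin{proof}
Let $q:=8^{nm}$, so that $q^{n+1}\le\rho(n,m)$. Cut a segment of length $q^{n+1}$ into $q$ equal pieces. If the product of some piece has larger rank than the product of the segment, pass to that piece and repeat. The rank rises at most $n$ times. We thus reach adjacent pieces with products $a_1,\dots,a_q$ such that each $a_i$ and $a_1\cdots a_q$ have the same rank $r$. Every product $a_i\cdots a_j$ then has rank $r$, image $\im a_i$ and kernel $\ker a_j$.

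For $1\le i<q$, fix bases of $K_i:=\ker a_i$ and $U_i:=\im a_{i+1}$. Let $A_{ij}$ be the determinant of the basis of $K_i$ followed by the basis of $U_j$. Then $A_{ij}\ne0$ if and only if $K_i\cap U_j=0$, and in particular $A_{ii}\neq0$. By Laplace expansion $\rk A\le\binom nr\le2^n$. The matrix with entries $A_{ij}A_{ji}$ therefore has rank at most $4^n$.

Join distinct $i,j$ by an edge if $A_{ij}A_{ji}\ne0$. An independent set indexes a nonsingular diagonal submatrix, so it has at most $4^n$ elements. The graph has $q-1\ge(4^n+1)^m\ge\binom{4^n+m}{m}$ vertices. By the Erd\H{o}s--Szekeres bound on Ramsey numbers, it has a clique $i_0<\dots<i_m$. The product $b_k:=a_{i_{k-1}+1}\cdots a_{i_k}$ has image $U_{i_{k-1}}$ and kernel $K_{i_k}$. Hence $b_1,\dots,b_m$ is rank-stable.
\end{proof}

\section{Algebraic Geometry Background}
Closures are taken in the Zariski topology over $\K$. We use standard properties of irreducible sets and linear algebraic groups~\cite{Hum}. In particular, a nonempty closed subsemigroup of $\GL_r(\K)$ is a group. The components of a closed group $G$ are the cosets of its identity component $G^\circ$. We also need three quantitative results.

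\begin{fact}[Masser~\cite{Mas}]\label{fact:masser}
There is an absolute constant $C$ with the following property. Let $\lambda_1,\dots,\lambda_r$ be nonzero elements of a number field of degree $\Delta$, of absolute logarithmic Weil height at most $h$, where $h\ge1$. Then the lattice $\{v\in\Z^r:\prod_i\lambda_i^{v_i}=1\}$ is generated by vectors whose entries have absolute value at most $(2r\Delta h)^{Cr}$.
\end{fact}

\begin{fact}[Dub\'e~\cite{Dube}]\label{fact:dube}
An ideal in $m$ variables that is generated in degree at most $\delta$ has, for every monomial order, a Gr\"obner basis of degree at most $2(\delta^2/2+\delta)^{2^{m-1}}$. Its elimination ideals are therefore generated in at most this degree.
\end{fact}

\begin{fact}[B\'ezout inequality~\cite{Heintz}]\label{fact:bezout}
The zero set of any collection of polynomials of degree at most $D\ge1$ in $m$ variables has at most $D^m$ isolated points.
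\end{fact}

\paragraph{Groups with dense rational points.}
The number of components of such a group is known to be bounded in terms of the matrix dimension~\cite[Lemma~2.4]{LMMSW}, and so is the length of a chain of such groups~\cite{NPSSW}. We need a polynomial bound on chains. It follows from the method of reduction modulo primes that Minkowski used for finite groups; see~\cite{Serre}. Put
\[ c:=\prod_{i=1}^n(2^i-1)(3^i-1)\le2^{3n^2}. \]

\begin{lemma}\label{lem:components}
Let $r\le n$, and let $G$ be a closed subgroup of $\GL_r(\K)$ in which rational matrices are dense. Then $[G:G^\circ]$ divides $c$. A strictly increasing chain of such subgroups has at most $8n^4$ members.
\end{lemma}

\begin{proof}
Let $e:=[G:G^\circ]$, and choose a rational matrix in each component. These matrices generate a group $\Gamma\subseteq\GL_r(\Z[1/N])$, for some $N$, that maps onto $G/G^\circ$. Let $p$ be a prime not dividing $2eN$, and embed $\K$ in $\cl{\Q_p}$.

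Suppose that $g\in\Gamma$ is congruent to the identity modulo $p$. Then $k\mapsto g^k=\exp(k\log g)$ is given by power series that converge on $\Z_p$. If a polynomial $P$ vanishes on $G^\circ$, then $P(g^k)=0$ for all multiples $k$ of $e$. By Strassmann's theorem $P(g^k)=0$ for all $k$, and so $g\in G^\circ$. Thus $G/G^\circ$ is a quotient of a subgroup of $\GL_r(\mathbb F_p)$. As $p\nmid e$, it follows that $e$ divides $\prod_{i=1}^r(p^i-1)$.

Write $e=2^ae'$ with $e'$ odd. By Dirichlet's theorem we may take $p\equiv3\pmod{2^a}$ and $p\equiv2\pmod{e'}$. Then $2^a$ divides $\prod_i(3^i-1)$ and $e'$ divides $\prod_i(2^i-1)$, so $e$ divides $c$.

In a chain, groups of equal dimension have the same identity component. A strict inclusion between them at least doubles the number of components. A chain therefore has at most $(n^2+1)(3n^2+1)\le8n^4$ members.
\end{proof}

\paragraph{Groups inside closed monoids.}
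Let $b$ be stable of rank $r$, and let $H_b$ be the set of matrices with the same image and kernel as $b$. In a basis adapted to $\im b\oplus\ker b$, the space $bM_nb$ consists of the block matrices $\operatorname{diag}(A,0)$ with $A\in M_r$. The set $H_b$ is the open subset in which $A$ is invertible, so $H_b\cong\GL_r(\K)$. If $b$ is rational, then the basis can be chosen rational.

Let $S$ be a submonoid of $M_n(\Q)$. For stable $b\in\cl S$, put $G_b:=\cl S\cap H_b$. This is a closed subgroup of $H_b$. If $b\in S$, then $G_b=bG_bb\subseteq\cl{bSb}$. The rational set $bSb\cap H_b$ is then dense in $G_b$, so Lemma~\ref{lem:components} applies to $G_b$.

The following is a version of Green's lemma from semigroup theory.

\begin{lemma}\label{lem:green}
Let $x,b,z\in\cl S$. If $b$ and $a:=xbz$ are stable and have the same rank, then $G_a\subseteq xG_bz$.
\end{lemma}

\begin{proof}
Let $y\in G_a$, and put $\alpha:=bzxb$ and $\gamma:=bzyxb$. Both $a^2=x\alpha z$ and $aya=x\gamma z$ have the rank of $b$. Hence $\alpha$ and $\gamma$ have this rank too, and they lie in $G_b$. Let $g:=b\alpha^{-1}\gamma\alpha^{-1}b\in G_b$, with inverses taken in $G_b$. Then
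\[ a(xgz)a=x\,\alpha\alpha^{-1}\gamma\alpha^{-1}\alpha\,z=aya. \]
The image of $xgz$ lies in $\im(xb)=\im a$, and its kernel contains $\ker(bz)=\ker a$. So both $xgz$ and $y$ belong to $aM_na$. The map $u\mapsto aua$ is injective on this space, whence $y=xgz$.
\end{proof}

\section{Bounding the Strahler Number}
We write $\langle\cdot\rangle$ for the generated monoid.

\begin{proposition}[Replacement]\label{prop:replace}
Let $K:=\kappa(n)$ and $A_1,\dots,A_K\in M_n(\Q)$. There are $1\le i<j\le K$ and $Y\in\cl{\langle A_1,\dots,A_i\rangle}$ such that
\[ A_K\cdots A_1=A_K\cdots A_{j+1}\;Y\;A_i\cdots A_1. \]
\end{proposition}

\begin{proof}
Let $m:=16n^4+1$, so that $\rho(n,m)\le K$. Lemma~\ref{lem:ramsey}, applied to $A_K,\dots,A_1$, gives indices $0\le j_0<\dots<j_m\le K$ such that the products $b_k:=A_{j_k}\cdots A_{j_{k-1}+1}$ form a rank-stable family. Define
\[ G^{(k)}:=\cl{\langle b_1,\dots,b_k\rangle}\cap H_{b_1}. \]
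The chain $G^{(1)}\subseteq G^{(3)}\subseteq\dots\subseteq G^{(m)}$ has $8n^4+1$ members, each with dense rational points. By Lemma~\ref{lem:components}, there is $k$ with $G^{(k)}=G^{(k+2)}$.

The matrices $b_{k+2}b_{k+1}b_k$ and $a:=b_{k+2}b_1b_k$ are stable, with the same image and kernel and with the rank of $b_1$. Lemma~\ref{lem:green}, for the monoid $\langle b_1,\dots,b_{k+2}\rangle$, gives $Y\in G^{(k+2)}$ with $b_{k+2}b_{k+1}b_k=b_{k+2}Yb_k$. Since $Y\in G^{(k)}$, we may take $i:=j_k$ and $j:=j_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strahler}]
Let $N_g(t)$ be the number of binary nodes of $t$ both of whose children have Strahler number at least $g$. The sequence $(N_g(t))_{g\ge0}$ has finite support. Write $t'\prec t$ if the sequences of $t'$ and $t$ differ and that of $t'$ is smaller at the largest index where they do. This relation is well-founded. We prove by induction along $\prec$ that $\mu(t)\in\cl{\mu(T_K)}$, where $K:=\kappa(n)$. We may assume that $t\notin T_K$.

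Descend from the root, always moving to a child of largest Strahler number. The number falls by at most one at each step and ends at $0$. For $0\le j\le K$, let $v_j$ be the last node of this path with number $j$, and let $t_j$ be the subtree at $v_j$. For $j\ge1$, the node $v_j$ is binary and both of its children have number $j-1$. Write $t_j=C_j[t_{j-1}]$ and $t=C'[t_K]$. Every side tree of $C_j$ has number at most $j-1$.

Apply Proposition~\ref{prop:replace} to the matrices $A_j:=\mu(C_j)$, obtaining $i<j$ and $Y$. For any composition $C$ of contexts from $\{C_1,\dots,C_i\}$, possibly empty and with repetitions allowed, let $t_C$ be the result of replacing the subtree $t_j$ of $t$ by $C[t_i]$.

\begin{claim}
$t_C\prec t$.
\end{claim}

The side trees of $C$ have number at most $i-1$, while $t_i$ has number $i$. So $C[t_i]$ has number $i$, which is less than $j$. Consequently no node outside the replaced subtree has its number increased. The subtree $t_i$ is unchanged. Every binary node of $C$ has a child of number at most $i-1$, and so does not count towards $N_g(t_C)$ for $g\ge i$. Hence $N_g(t_C)\le N_g(t)$ for all $g\ge i$. The inequality is strict for $g=i$, because the deleted node $v_j$ had two children of number $j-1\ge i$. This proves the claim.

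Consider the linear map $\Phi(Z):=\mu(C')A_K\cdots A_{j+1}\,Z\,\mu(t_i)$. It sends $\mu(C)$ to $\mu(t_C)$, which lies in $\cl{\mu(T_K)}$ by induction. The matrices $\mu(C)$ make up $\langle A_1,\dots,A_i\rangle$. By continuity, $\mu(t)=\Phi(Y)$ lies in $\cl{\mu(T_K)}$.
\end{proof}

\section{Patterns for Matrix Monoids}
For $W\ge2$, we write $E(W)$ for any quantity bounded by $W^{2^{\poly(n)}}$. Applying one bound $W\mapsto W^{2^{p(n)}}$ a total of $j$ times gives $W^{2^{jp(n)}}$. This is again $E(W)$ when $j$ is polynomial in $n$.

\subsection{Patterns and Their Equations}
Let $x$ be a rational vector, a rational matrix, or the coefficient array of a rational multilinear map. If $q$ is the least common denominator of its entries, then the \emph{height} of $x$ is
\[ h(x):=\log_2\max(2,\,q,\,\|qx\|_1), \]
where $\|\cdot\|_1$ is the sum of the absolute values of the entries. We have $h(xy)\le h(x)+h(y)$ for matrices, and $h(F(x_1,\dots,x_k))\le h(F)+\sum_ih(x_i)$ for multilinear $F$.

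A stable matrix $g\in M_n(\Q)$ is \emph{connected} if $g^+:=\{g^k:k\ge1\}$ has irreducible closure. For any stable rational $g$, the closure of $g^+$ in $H_g$ is a group $G$, so $\cl{g^+}$ contains the identity of $H_g$. Moreover, $g^c$ is connected. Indeed, the closure of $(g^c)^+$ in $H_g$ has finite index in $G$ and lies in $G^\circ$ by Lemma~\ref{lem:components}, so it equals $G^\circ$.

A \emph{pattern} is a finite formula whose subformulas take values in $\Q^n$ or $M_n(\Q)$. Its inner nodes are rational linear or bilinear maps, such as matrix multiplication. Its leaves are rational constants or symbols $g^+$ with $g$ connected. An \emph{instance} is a value obtained by choosing a power of $g$ independently at each leaf $g^+$. The closure $\cl\pi$ of the set of instances of a pattern $\pi$ is irreducible. The \emph{weight} of a pattern is the sum of the heights of its labels, where $g^+$ counts as $h(g)$. The weight of a finite family of patterns is the sum of the weights of its members.

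\begin{lemma}\label{lem:degree}
Let $\pi_1,\dots,\pi_l$ be a family of weight at most $W$, with values in a common space. The vanishing ideal of $\cl{\pi_1}\cup\dots\cup\cl{\pi_l}$ is generated in degree $E(W)$.
\end{lemma}

\begin{proof}
We first parametrize a leaf $g^+$. Let $g=g_sg_u$ be the Jordan decomposition in $H_g$. The closure of $g^+$ in $H_g$ is the direct product of the closed groups generated by $g_s$ and by $g_u$, and both are connected~\cite[\S15]{Hum}. The second is $\{\exp(z_0\log g_u):z_0\in\K\}$, whose entries have degree less than $n$ in $z_0$. In an eigenbasis, the first is the torus
\[ \textstyle\{x\in(\K^*)^r:\prod_ix_i^{v_i}=1\text{ for all }v\in\Lambda\}, \]
where $\Lambda$ is the lattice of multiplicative relations among the $r$ nonzero eigenvalues of $g$. These eigenvalues lie in a field of degree at most $n!$ and have Weil height at most $2W$. By Fact~\ref{fact:masser} and Cramer's rule, the orthogonal complement of $\Lambda$ in $\Q^r$ has a basis of integer vectors $u_1,\dots,u_e$ with entries of size $E(W)$. The monomial map $z\mapsto(\prod_jz_j^{u_{j,i}})_{i\le r}$ has as its image a closed $e$-dimensional subgroup of the torus, and hence the whole torus. So $\cl{g^+}$ is the closure of the image of a rational map whose numerators and common denominator have degree $E(W)$.

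Give each leaf its own parameters. There are at most $W$ leaves, and degrees add at bilinear nodes. Thus $\cl{\pi_j}$ is the closure of the image of a rational map $(P_{j,i}(z)/Q_j(z))_i$ of degree $E(W)$. Choose a point where the differential of this map has rank $\dim\cl{\pi_j}$. Restrict the map to an affine subspace of that dimension through the point, complementary to the kernel of the differential. The image remains dense. We may therefore assume that $z$ consists of $n^2$ variables.

The ideal $J_j:=\langle yQ_j(z)-1,\ x_i-yP_{j,i}(z)\text{ for all }i\rangle$ has quotient ring $\K[z,1/Q_j]$. So $J_j\cap\K[x]$ is the vanishing ideal of $\cl{\pi_j}$. With a further variable $w$, let $J$ be generated by $\prod_{j=1}^l(w-j)$ and by the ideals $J_j\prod_{i\ne j}(w-i)$. By the Chinese remainder theorem,
\[ \textstyle\K[w,x,y,z]/J\cong\prod_j\K[x,y,z]/J_j. \]
Hence $J\cap\K[x]$ is the vanishing ideal of the union. Since $l\le W$, the ideal $J$ is generated in degree $E(W)$. It involves at most $2n^2+2$ variables, so Fact~\ref{fact:dube} completes the proof.
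\end{proof}

For the rest of this section, fix a family $\mathcal P$ of matrix-valued patterns of weight at most $W$. Let $S$ be the monoid generated by their instances. The next lemma is a quantitative form of escape from subvarieties; compare~\cite{EMO}.

\begin{lemma}\label{lem:escape}
Let $P$ be a polynomial of degree at most $D\geq1$, and let $R:=(D+1)^{n^2}$.
\begin{enumerate}
\item If $P$ is nonzero at some instance of a pattern of weight at most $W$, then it is nonzero at an instance of height at most $RW$.
\item If $P$ is nonzero at some element of $S$, then it is nonzero at an element of $S$ of height at most $R^2W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of polynomials of degree at most $D$ on $M_n$. It has dimension at most $R$.

For Item~1, fix the exponents at all leaves but one leaf $g^+$. The value of $P$ is then $Q(g^k)$ for some $Q\in\mathcal V$. Apply the Cayley--Hamilton theorem to the operator $Q(x)\mapsto Q(gx)$ on $\mathcal V$. It shows that if $Q(g^k)=0$ for $1\le k\le R$, then $Q(g^k)=0$ for all $k\ge1$. So we can make the exponents at most $R$, one after another.

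For Item~2, let $I_j\subseteq\mathcal V$ consist of the polynomials that vanish on all products of at most $j$ instances. Then $Q\in I_{j+1}$ if and only if $Q\in I_0$ and $Q(y\,\cdot)\in I_j$ for all instances $y$. The descending chain $(I_j)$ is thus constant from its first repetition onwards. Hence $P$ is nonzero on a product of at most $R$ instances. Apply Item~1 to each factor in turn.
\end{proof}

\subsection{Patterns for Groups}
\begin{proposition}\label{prop:group}
Let $b\in S$ be stable with $h(b)\le W$. For each of the at most $c$ components $C$ of $G_b$, there is a pattern of weight $E(W)$ whose instances lie in $S\cap C$ and are dense in $C$.
\end{proposition}

\begin{proof}
Write $G:=G_b$. Let $\Delta(x)$ be the determinant of $bxb$ acting on $\im b$. It has degree at most $n$, and for $x\in S$ we have $\Delta(x)\ne0$ if and only if $bxb\in G$. Note also that $x\mapsto bxb$ permutes $G$.

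We begin with $G^\circ$. We construct patterns $\pi_j=g_1^+\cdots g_j^+$ in which each $g_i\in S\cap G^\circ$ is connected, starting from $g_1:=b^c$. Each $\cl{\pi_j}$ is irreducible, lies in $\cl{G^\circ}$, and contains the identity of $G$. Let $W_j\ge W$ bound the weight of $\pi_j$.

Suppose that $\cl{\pi_j}\ne\cl{G^\circ}$. By Lemma~\ref{lem:degree}, some polynomial $P$ of degree $E(W_j)$ vanishes on $\cl{\pi_j}$ but not on $G^\circ$. The $c$-th powers are dense in $G^\circ$, since the differential of the power map at the identity is multiplication by $c$. Hence the polynomial
\[ \Delta(x)\,P\bigl((bxb)^c\bigr) \]
is not identically zero on $G$, and so not on $S$. By Lemma~\ref{lem:escape}, it is nonzero at some $x\in S$ of height $E(W_j)$. The matrix $g_{j+1}:=(bxb)^c$ is connected and lies in $G^\circ$, but not in $\cl{\pi_j}$. The set $\cl{\pi_{j+1}}$ contains both $\cl{\pi_j}$ and $g_{j+1}$, so it has larger dimension than $\cl{\pi_j}$. Also $W_{j+1}=E(W_j)$. After at most $n^2$ rounds we have a pattern $\pi$ of weight $E(W)$ with $\cl\pi=\cl{G^\circ}$.

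The closure of any component of $G$ is the image of $\cl{G^\circ}$ under an invertible linear map. By Lemma~\ref{lem:degree}, it is therefore defined by equations of degree $E(W)$. For each component $C'\ne C$, choose such an equation for $\cl{C'}$ that fails on $C$. Their product $P$ has degree $E(W)$ and, by irreducibility, does not vanish identically on $C$. Lemma~\ref{lem:escape}, applied to $\Delta(x)P(bxb)$, gives $x\in S$ of height $E(W)$ with $bxb\in C$. The pattern $(bxb)\cdot\pi$ is as required.
\end{proof}

\subsection{Patterns for Monoids}
\begin{proposition}\label{prop:monoid}
There is a family of patterns of weight $E(W)$ whose instances form a dense subset of $S$.
\end{proposition}

\begin{proof}
We identify a word of matrix-valued patterns with their product, and the empty word with the identity matrix. Say that a tuple of nonempty words $(\sigma_1,\dots,\sigma_m)$ is \emph{rank-stable of rank $r$} if all instances of the $\sigma_i$ have rank at most $r$, and some tuple of instances is a rank-stable family of rank $r$. The rank-stable families of rank $r$ then form a dense open subset of $\cl{\sigma_1}\times\dots\times\cl{\sigma_m}$, defined by the conditions $\rk(x_ix_j)\ge r$.

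Put $N:=\rho(n,6)$. We define families $\mathcal P=\mathcal F_{n+1}\subseteq\mathcal F_n\subseteq\dots\subseteq\mathcal F_0$, all of whose instances lie in $S$. Suppose that $\mathcal F_{r+1}$ has been defined and has weight at most $W_{r+1}\ge W$. Consider each rank-stable quadruple of rank $r$ that consists of words over $\mathcal F_{r+1}$ of length at most $N$. For each of them, fix a rank-stable family $(b_1,\dots,b_4)$ of instances, of rank $r$ and height $E(W_{r+1})$. To see that this is possible, take a product of $r\times r$ minors, one from each $x_ix_j$, that is not identically zero, and apply Lemma~\ref{lem:escape}(1) to each argument in turn.

We obtain $\mathcal F_r$ from $\mathcal F_{r+1}$ by adding, for each quadruple, the patterns that Proposition~\ref{prop:group} provides for the components of $G_{b_1}$. We call these the \emph{loops} of $b_1$, and say that they have rank $r$. There are at most $(W_{r+1}+1)^{4N}$ quadruples, so $W_r=E(W_{r+1})$. Hence $\mathcal F_0$ has weight $E(W)$.

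\begin{claim}
If $\sigma$ is a word of length $N$ over $\mathcal F_0$, then $\cl\sigma$ is covered by the closures of finitely many shorter words over $\mathcal F_0$.
\end{claim}

Choose instances $y_1,\dots,y_N$ of the letters of $\sigma$ so that each product $y_i\cdots y_j$ has the largest rank of any instance of the corresponding factor of $\sigma$. This is possible because we are imposing finitely many nonempty open conditions on an irreducible set. Lemma~\ref{lem:ramsey} then gives a factor $\sigma_1\cdots\sigma_6$ of $\sigma$ such that $(\sigma_1,\dots,\sigma_6)$ is rank-stable, say of rank $r$. This factor contains no loop of rank less than $r$. By continuity of multiplication, it suffices to prove the assertion of the claim for some factor of $\sigma$. There are two cases.

\emph{Case 1: no loop of rank $r$ occurs in $\sigma_1\cdots\sigma_4$.} Then $\sigma_1,\dots,\sigma_4$ are words over $\mathcal F_{r+1}$. Let $(b_1,\dots,b_4)$ be the family fixed for this quadruple, and put $b:=b_1$. Consider the tuples $(x_1,\dots,x_4)\in\cl{\sigma_1}\times\dots\times\cl{\sigma_4}$ for which $(b,x_1,\dots,x_4)$ is rank-stable. They form an open set, which contains $(b_1,\dots,b_4)$ and is therefore dense. For such a tuple, $x_1x_2x_3x_4$ lies in $G_a$ with $a:=x_1bx_4$. By Lemma~\ref{lem:green} it lies in $x_1G_bx_4$. Thus
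\[ \cl{\sigma_1\sigma_2\sigma_3\sigma_4}\subseteq\bigcup_{\lambda\text{ a loop of }b}\cl{\sigma_1\lambda\sigma_4}. \]

\emph{Case 2: $\sigma_i=\tau\lambda\tau'$ for some $i\le4$, where $\lambda$ is a loop of some matrix $b$ of rank $r$.} For a dense set of instances $u,g,u',x',x''$ of $\tau,\lambda,\tau',\sigma_{i+1},\sigma_{i+2}$, the family $(ugu',x',x'')$ is rank-stable of rank $r$. Then $ugu'x'x''$ lies in $G_a$ with $a:=u\cdot g\cdot u'x''$. Since $g\in G_b$, we have $G_g=G_b$, and Lemma~\ref{lem:green} gives $ugu'x'x''\in uG_bu'x''$. Thus
\[ \cl{\sigma_i\sigma_{i+1}\sigma_{i+2}}\subseteq\bigcup_{\lambda'\text{ a loop of }b}\cl{\tau\lambda'\tau'\sigma_{i+2}}. \]

In both cases the words on the right are shorter than the word on the left. This proves the claim.

Every element of $S$ is an instance of a word over $\mathcal F_0$. By the claim and induction on length, it lies in the closure of a word of length less than $N$. These short words have all their instances in $S$, and their total weight is $E(W)$.
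\end{proof}

\section{Algorithm for Tree Closure}
A \emph{$k$-step} is a context $f(\Box)$, $f(t,\Box)$ or $f(\Box,t)$ with $t\in T_{k-1}$. Applying a $k$-step to a tree in $T_k$ gives a tree in $T_k$. Conversely, if a tree in $T_k$ has a binary root, then one of its two subtrees lies in $T_{k-1}$. So $T_k$ is exactly the set of trees obtained from leaves by sequences of $k$-steps.

\begin{proposition}\label{prop:bound}
The vanishing ideal of $\mu(T_k)$ is generated in degree at most $D:=s^{2^{(k+1)\poly(n)}}$.
\end{proposition}

\begin{proof}
We construct families $\mathcal P_k$, of weight at most $W_k\ge s$, whose instances form a dense subset of $\mu(T_k)$. Start with $\mathcal P_{-1}:=\emptyset$ and $W_{-1}:=s$.

The matrices of $f(t,\Box)$ and $f(\Box,t)$ are linear functions of $\mu(t)$, with the same coefficients as $\mu_f$. Apply these functions to the members of $\mathcal P_{k-1}$, and add the constant matrices of the unary symbols. The result is a family of weight $E(W_{k-1})$ whose instances form a dense subset of the matrices of $k$-steps. These instances generate a dense submonoid of the monoid generated by all $k$-steps. Proposition~\ref{prop:monoid} gives patterns for this submonoid. Multiplying them by the vectors of the leaf symbols gives $\mathcal P_k$, with $W_k=E(W_{k-1})$.

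Hence $W_k\le s^{2^{(k+1)\poly(n)}}$, and the proposition follows from Lemma~\ref{lem:degree}.
\end{proof}

The patterns serve only to prove this bound. The algorithm does not construct them.

\begin{proof}[Proof of Theorem~\ref{thm:level}]
We compute all vanishing polynomials of degree at most $D$ by the linear-algebra method of~\cite{MOS}, taking care to use small trees. For a tree $t$, let $\nu(t)\in\Q^R$ list the values at $\mu(t)$ of all monomials of degree at most $D$. Here $R\le(D+1)^n$. The vector $\nu(f(t))$ depends linearly on $\nu(t)$, and $\nu(f(t,t'))$ depends bilinearly on $\nu(t)$ and $\nu(t')$.

Put $B_{-1}:=\emptyset$. For $j=0,\dots,k$ we build $B_j\subseteq T_j$, starting from the empty set. A \emph{candidate} is a leaf, or the result of applying to a member of $B_j$ a $j$-step whose side tree, if any, lies in $B_{j-1}$. As long as some candidate $t$ has $\nu(t)$ outside the span of $\nu(B_j)$, add $t$ to $B_j$. At most $R$ trees are added. By multilinearity and induction on $j$, the final span contains the vectors of all leaves and is closed under all $j$-steps. It is therefore the span of $\nu(T_j)$.

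If the trees in $B_{j-1}$ have at most $z$ nodes, then those in $B_j$ have at most $R(z+1)$ nodes. All trees that occur thus have $O((2R)^{k+1})$ nodes. The bit sizes and the running time are consequently polynomial in $sR^{k+1}$, which is within the stated bound.

Finally, output a basis of the rational polynomials of degree at most $D$ that vanish on $\mu(B_k)$. These span all polynomials of degree at most $D$ that vanish on $\mu(T_k)$. By Proposition~\ref{prop:bound}, they generate the vanishing ideal.
\end{proof}

\section{Lower Bounds}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We simulate a binary counter with bits $1,\dots,m$, where bit $1$ is the least significant. Each letter acts on each bit by a partial injection of $\{0,1\}$:
\begin{itemize}
\item $a_i$, for $1\le i\le m$, acts as $1\mapsto0$ on bits $j<i$, as $0\mapsto1$ on bit $i$, and as the identity on bits $j>i$;
\item $\bar a_i$ acts as the inverse of $a_i$;
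\item $z$ acts as $1\mapsto1$ on every bit;
\item $b_0$ and $b_1$ act as the identity.
\end{itemize}
A word is \emph{defined} at a counter value $v$ if its action, read from left to right, is defined on every bit of $v$. At each $v<2^m-1$ exactly one $a_i$ is defined, and it leads to $v+1$. At $2^m-1$ no $a_i$ is defined, and this is the only value at which $z$ is defined.

Let $\varphi$ be block diagonal with $m+1$ blocks of size $2$. Block $j\le m$ is the $0/1$ matrix of the action on bit $j$. The last block is $\left(\begin{smallmatrix}2&\epsilon\\0&1\end{smallmatrix}\right)$ for $b_\epsilon$ and the identity for all other letters. It determines the subsequence of letters $b_0,b_1$ in a word. The first $m$ blocks take only finitely many values on $\Sigma^*$. So if exactly $p$ matrices of $\varphi(L)$ satisfy some condition on these blocks, then $\cl{\varphi(L)}$ has at least $p$ isolated points.

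Consider the grammar
\[ X\to a_iXX\bar a_i\quad(1\le i\le m),\qquad X\to zb_0\mid zb_1. \]
By induction on derivations, a generated word that is defined at $v$ leads back to $v$. Its derivation tree is the complete binary tree of height $2^m-1-v$. The productions at inner nodes are determined by $v$, and those at the leaves are arbitrary. The generated words that lead from $0$ to $0$ thus have exactly $2^\ell$ images, where $\ell=2^{2^m-1}$. By Fact~\ref{fact:bezout}, equations of degree at most $D$ for the closure require $D^{d^2}\ge2^\ell$.

For the second statement, take the monoid generated by the matrices $\varphi(a_ib_\epsilon)$. The products that lead from $0$ to $2^m-1$ have exactly $\ell=2^m-1$ factors and take $2^\ell$ values. The same argument applies.
\end{proof}

The grammar above defines a weighted tree automaton on $M_d(\Q)$ whose closure has isolated points that arise only from trees of Strahler number $2^m-1$. So the bound in Theorem~\ref{thm:strahler} cannot be made smaller than $2^{\Omega(\sqrt n)}$.

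\appendix
\section{Proofs of Proposition~\ref{prop:sorts} and Corollary~\ref{cor:apps}}\label{app:sorts}

\begin{proof}[Proof of Proposition~\ref{prop:sorts}]
A multi-affine map $F(x_1,\dots,x_k)$ is a linear function of the tensor $(x_1,1)\otimes\dots\otimes(x_k,1)$. By building this tensor one factor at a time in new sorts, we may assume that all rules have arity at most two.

Write $\Q^n=\bigoplus_X(\Q^{n_X}\oplus\Q)$. Let $\iota_X(v)$ be the vector that equals $(v,1)$ in block $X$ and is zero elsewhere. Introduce a symbol $f$ for each rule $X\leftarrow F(X_1,\dots,X_k)$. Let $\mu_f$ be the multilinear map that reads only block $X_i$ of its $i$-th argument and satisfies
\[ \mu_f\bigl(\iota_{X_1}(v_1),\dots,\iota_{X_k}(v_k)\bigr)=\iota_X\bigl(F(v_1,\dots,v_k)\bigr). \]
By induction, a well-sorted tree of sort $X$ evaluates to $\iota_X(v)$, where $v$ is its value in the system. Every other tree evaluates to $0$.

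If $P$ vanishes on $\mu(T)$, then $P\circ\iota_X$ vanishes on $V(X)$. Conversely, let $Q$ vanish on $V(X)$, and write the coordinates of block $X$ as $(v,w)$. Then $P:=w\,Q(v)$ vanishes on $\mu(T)$, and $P\circ\iota_X=Q$. So the ring morphism $P\mapsto P\circ\iota_X$ maps the vanishing ideal of $\mu(T)$ onto that of $V(X)$. In particular, it maps generators to generators.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
\emph{Item 1.} A state is a vector that lists the global variables, the local variables of the current procedure, and a constant $1$. An assignment edge $\ell\to\ell'$ acts by $x\mapsto Ax$. A call edge $\ell\to\ell'$ is described by three matrices $A,B,J$. The callee starts in state $Jx$, and if it ends in state $y$ then the caller resumes in state $Ax+By$. The program starts in a fixed rational state. An arbitrary input value can be simulated by a loop of increments without changing the closure, since $\mathbb N^k$ is Zariski dense.

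For each location $\ell$ we use two sorts. The sort $P_\ell$ contains the matrices of the paths from the entry of the enclosing procedure to $\ell$ on which all calls have returned. The sort $R_\ell$ contains the states reachable at $\ell$. The identity matrix belongs to $P_\ell$ for every entry $\ell$, and the initial state belongs to $R_\ell$ for the entry $\ell$ of the main procedure.

An assignment edge gives the rule $x\mapsto Ax$ from $P_\ell$ to $P_{\ell'}$ and from $R_\ell$ to $R_{\ell'}$. Consider a call edge whose callee has entry $e$ and exit $e'$. It gives the rule $x\mapsto Jx$ from $R_\ell$ to $R_e$. It also gives the rule
\[ (x,M)\mapsto(A+BMJ)\,x \]
from $P_\ell\times P_{e'}$ to $P_{\ell'}$ and from $R_\ell\times P_{e'}$ to $R_{\ell'}$. All these rules are multi-affine. The invariants at $\ell$ form the vanishing ideal of $V(R_\ell)$.

\emph{Item 2.} A nonterminal of a multiple context-free grammar derives tuples of words of a fixed length $k$. We may assume that each production uses every component of its arguments exactly once~\cite{Seki}. Represent a tuple $(w_1,\dots,w_k)$ by $\varphi(w_1)\otimes\dots\otimes\varphi(w_k)$. The tensor that a production outputs is linear in the matrix of each input component. It is therefore a multilinear function of the input tensors, and we obtain a multi-affine system. The start symbol has $k=1$, so its set of values is $\varphi(L)$.

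\emph{Item 3.} The reachability language of an integer VASS with $k$ counters is the image of the word problem of $\Z^k$ under a rational transduction. Ho~\cite{Ho} constructs a multiple context-free grammar for this word problem, and multiple context-free languages are effectively closed under rational transductions~\cite{Seki}. So Item~2 applies.
\end{proof}

\end{document}
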